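\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[bookmarks=false]{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Glc}{\mathcal{G}_{\mathrm{lc}}}
\newcommand{\Ufin}{\mathcal{U}_{\mathrm{fin}}}
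\newcommand{\FH}{\mathrm{FH}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}

\begin{document}

\title[Superrigidity of Gaussian actions]{W$^*$-superrigidity of Gaussian actions from vanishing cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a linear criterion for cocycle superrigidity. Let $\pi$ be a weakly mixing orthogonal representation of a finitely generated group $\Gamma$. Assume that $H^1(\Gamma,\sigma)=0$ whenever $\sigma$ is weakly contained in a tensor product $\pi\otimes\rho$. Then every cocycle of the Gaussian action of $\pi$ with values in a locally compact group with a bi-invariant metric is cohomologous to a homomorphism. The criterion has a converse. In particular, the tempered Gaussian actions of a non-amenable finitely presented group are all cocycle superrigid if and only if its first $\ell^2$-Laplacian is invertible. For cocompact lattices in $\SO(n,1)$, $n\geq4$, and $\SU(n,1)$, $n\geq2$, we describe all isomorphisms of the Gaussian crossed products, under an optimal bound on the critical exponent of $\pi$. No mixing assumption is needed.
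\end{abstract}

\maketitle

\section{Introduction}

A free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is \emph{W$^*$-superrigid} if any free ergodic pmp action with an isomorphic crossed product is conjugate to it. For Gaussian actions, such results rest on a statement about measurable cocycles. An action is \emph{$G$-cocycle superrigid} if every cocycle $w:\Gamma\times X\to G$ has the form $w(g,x)=\varphi(gx)\delta(g)\varphi(x)^{-1}$, with $\varphi:X\to G$ measurable and $\delta:\Gamma\to G$ a homomorphism.

\begin{theo}[Popa, \cite{Po07,Po08}; see also \cite{Fu07}]
Weakly mixing Gaussian actions of property (T) groups, and Bernoulli actions of non-amenable products of two infinite groups, are $G$-cocycle superrigid for every closed subgroup $G$ of the unitary group of a separable finite von Neumann algebra.
\end{theo}

This class of targets is denoted by $\Ufin$. Ioana \cite{Io11} and Ioana, Popa and Vaes \cite{IPV13} went on to prove W$^*$-superrigidity for the Bernoulli actions of these groups, when they are ICC. Boutonnet extended their work as follows.

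\begin{theo}[Boutonnet, \cite{Bo13}]
Let $\pi$ be a mixing orthogonal representation of an ICC group $\Gamma$. Suppose that $\Gamma$ has an infinite normal subgroup with the relative property (T), or that $\Gamma$ is a non-amenable product of two infinite groups and a tensor power of $\pi$ is tempered. Then the Gaussian action of $\pi$ is W$^*$-superrigid.
\end{theo}

Here \emph{tempered} means weakly contained in the regular representation $\lambda$. Further groups with cocycle superrigid Bernoulli actions were found in \cite{PS12,TD20,BTD18,Di22}. The rigidity in these examples comes from property (T), or from exact or approximate commutation. The real dividing line is expected to be cohomological. Indeed, Peterson and Sinclair \cite{PS12} showed that the Gaussian action of a weakly mixing $\pi$ is not $\T$-cocycle superrigid if $H^1(\Gamma,\pi)\neq0$. Whether vanishing of cohomology conversely forces superrigidity is the subject of a conjecture going back to Popa; see \cite{PS12} and \cite[Problem IV]{Io18}. We prove such a converse, for arbitrary representations.

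We begin with the main application. Denote by $\Glc$ the class of locally compact second countable groups with a compatible bi-invariant metric. It contains all countable groups, all compact metrizable groups, and more generally all locally compact groups in $\Ufin$.

Let $\bH$ be the real hyperbolic space of dimension $n\geq4$, or the complex hyperbolic space of complex dimension $n\geq2$, with maximal sectional curvature $-1$. Its volume entropy is $\hh=n-1$, respectively $\hh=2n$. Let $\Gamma$ be a cocompact lattice in $\bG=\operatorname{Isom}(\bH)^0$, and fix $o\in\bH$. The \emph{critical exponent} $\hh(\pi)\in[0,\hh]$ of a representation $\pi$ of $\Gamma$ is the infimum of the $s>0$ with the following property: $\pi$ is weakly contained in a unitary representation $\sigma_0$ having a dense subspace $D$ such that
\begin{equation}\label{poincare}
\sum_{g\in\Gamma}\vert\langle\sigma_0(g)\xi,\xi'\rangle\vert\,e^{-s\,d(o,go)}<\infty\qquad\text{for all }\xi,\xi'\in D.
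\end{equation}

\begin{thma}
Let $\Gamma<\bG$ be as above and let $\pi$ be a faithful orthogonal representation of $\Gamma$ with $\hh(\pi)<\hh-1$. Then the Gaussian action $\Gamma\curvearrowright X$ is $G$-cocycle superrigid for all $G\in\Glc$, and it is W$^*$-superrigid.

More precisely, let $\Lambda\curvearrowright Y$ be a free ergodic pmp action. Up to a unitary conjugacy, every isomorphism $L^\infty(X)\rtimes\Gamma\to L^\infty(Y)\rtimes\Lambda$ has the form
\begin{equation}\label{standard}
au_g\mapsto\chi(g)\,(a\circ\Psi^{-1})\,v_{\delta(g)},
\end{equation}
where $\chi$ is a character, $\delta:\Gamma\to\Lambda$ is an isomorphism and $\Psi:X\to Y$ is a $\delta$-conjugacy.

For every such $\Gamma$, there is a mixing $\pi$ with $\hh(\pi)=\hh-1$ for which both $\T$-cocycle superrigidity and the description \eqref{standard} fail.
\end{thma}

The theorem covers all non-zero tempered representations. It also covers faithful representations with a dense subspace of $\ell^p$-coefficients for some $p<\hh$, and those for which $\pi^{\otimes k}$ is tempered for some $k<\hh/2$ (Remark \ref{exponents}). These lattices have the Haagerup property and are hyperbolic, so neither of the two theorems quoted above applies to them.

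Theorem A is a consequence of a general criterion.

\begin{defn*}
Given a representation $\pi$ of $\Gamma$, let $\cJ(\pi)$ be the class of representations that are weakly contained in $\pi\otimes\rho$ for some unitary representation $\rho$. We say that $\Gamma$ has \emph{property $(\FH_\pi)$} if $H^1(\Gamma,\sigma)=0$ for all $\sigma\in\cJ(\pi)$.
\end{defn*}

\begin{thmb}
Let $\Gamma$ be a finitely generated group and $\pi$ a weakly mixing orthogonal representation. If $\Gamma$ has property $(\FH_\pi)$, then the Gaussian action of $\pi$ is $G$-cocycle superrigid for all $G\in\Glc$.
\end{thmb}

Property (T) groups have $(\FH_\pi)$ for every $\pi$, and products of two finitely generated non-amenable groups have $(\FH_\lambda)$ (Remark \ref{products}). So these two sources of superrigidity are instances of one mechanism. The criterion is exact in the following sense. Recall that $\pi$ is \emph{non-amenable} if $\pi\otimes\bar\pi$ has no almost invariant vectors.

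\begin{thmc}
Let $\Gamma$ be finitely generated and $\pi$ a non-amenable orthogonal representation. The following are equivalent.
\begin{enumerate}[(1)]
\item $\Gamma$ has property $(\FH_\pi)$.
\item The Gaussian action of every orthogonal representation in $\cJ(\pi)$ is $G$-cocycle superrigid for all $G\in\Glc$.
\item The Gaussian action of every orthogonal representation in $\cJ(\pi)$ is $\T$-cocycle superrigid.
\end{enumerate}
If $\Gamma$ is finitely presented and non-amenable and $\pi=\lambda$, these conditions hold if and only if the Laplacian on $\ell^2$ $1$-cochains of the Cayley complex is invertible.
\end{thmc}

The vanishing of the first $\ell^2$-Betti number says that this Laplacian is injective. Theorem C thus proves the conjectured superrigidity, for locally compact targets, when injectivity is strengthened to invertibility. It also shows that invertibility is necessary if all tempered Gaussian actions are to be superrigid. For example, by Gromov's theorem \cite{Gr91} and \cite[Chapter 2]{Lu02}, the Laplacian is invertible for fundamental groups of closed negatively curved K\"ahler manifolds of complex dimension at least $2$. Their non-zero tempered Gaussian actions are W$^*$-superrigid by Theorem \ref{wstar} below.

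\subsection*{Steps of the proof}
Let $w$ be a cocycle. As in Popa's work, we compare the two cocycles obtained from $w$ by rotating $X\times X$ through small opposite angles.
\begin{enumerate}[{\bf Step (1).}]
\item An approximate intertwiner between them has an error term. After rescaling, this error becomes a $1$-cocycle $b$ in an ultraproduct of Hilbert spaces.
\item The part of $b$ carried by bounded functions is odd for a symmetry of the deformation. Hence it takes values in a representation in $\cJ(\pi)$.
\item The rest of $b$ is carried by sets of vanishing measure. We show that it also takes values in a representation in $\cJ(\pi)$.
\item Therefore $b$ is a coboundary, and this allows us to halve the error. Iterating produces an exact intertwiner, and Popa's untwisting theorem finishes the proof.
\end{enumerate}

\subsection*{The main difficulty}
If $w$ were differentiable along the deformation, its derivative would be a cocycle into a member of $\cJ(\pi)$. A measurable cocycle has no derivative. When the target is discrete, the whole error consists of jumps of size one on rare events, so no first order expansion is available.

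Step (3), which is Theorem \ref{keythm}, replaces the derivative. We realize $X$ as the endpoint of a Brownian motion in the Hilbert space of $\pi$. To force a rare event, this Brownian motion needs a drift of large energy. Events of comparable likelihood need drifts that differ by a bounded amount. So the \emph{direction} of the drift is an almost equivariant field of unit vectors in a multiple of $\pi$.

The drift and its entropy formula are due to F\"ollmer \cite{Fo85}; see also \cite{Le13}. The closest results to Theorem \ref{keythm} that we know of are those of Fr\k{a}czyk \cite{Fr25} and of Cs\'oka, Mester and Pete \cite{CMP25}. They show that sparse factor of iid subsets of exact groups are almost hyperfinite, a phenomenon related to the theorem of Chifan and Ioana \cite{CI10}. The threshold in Theorem A is the one that Shalom \cite{Sh00} found for linear cohomology, and Section 5 follows his circle of ideas.

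\subsection*{What is not proved}
Our argument uses local compactness of the target, so we do not obtain all of $\Ufin$. We also say nothing about groups whose first $\ell^2$-Laplacian is injective but not invertible. For the passage from cocycles to von Neumann algebras we rely on the uniqueness of Cartan subalgebras proved by Popa and Vaes \cite{PV14}.

\subsection*{Organization of the article}
Section 2 collects preliminaries. Section 3 contains the key theorem. Theorems B and C are proved in Section 4, and Theorem A in Section 5.

\section{Preliminaries}

\subsection{Representations}
An orthogonal representation is identified with its complexification when we speak of weak containment or of $\cJ(\pi)$. Gaussian actions are built on separable Hilbert spaces, which we may assume to be non-zero. We refer to \cite{BHV08} for the following facts.

The class $\cJ(\pi)$ is stable under weak containment, direct sums, and tensor products with arbitrary representations. It is also stable under ultraproducts, since an ultraproduct of representations is weakly contained in their direct sum. A cocycle into a Hilbert space is a coboundary if and only if it is bounded. Finally, if $H^1(\Gamma,\sigma)=0$ and $\sigma$ has no non-zero invariant vector, then $\sigma$ has no almost invariant vectors.

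Let $\Gamma=\langle S\mid R\rangle$ be finitely presented. Let $d_0,d_1$ be the coboundary matrices of the Cayley complex, with entries in $\Z\Gamma$, and put $\Delta_1=d_0d_0^*+d_1^*d_1$. The next statement is well known; compare \cite{BN20}.

\begin{prop}\label{laplacian}
A non-amenable finitely presented group has $(\FH_\lambda)$ if and only if $\Delta_1$ is invertible on $\ell^2(\Gamma)^S$.
\end{prop}
\begin{proof}
By Fell's absorption principle, $\cJ(\lambda)$ is the class of tempered representations. Such a representation $\sigma$ has no almost invariant vectors, so its space of coboundaries is closed. Hence $H^1(\Gamma,\sigma)\simeq\ker\sigma(\Delta_1)$. If $\Delta_1$ is invertible in $M_S(C^*_r\Gamma)$, all these kernels vanish. Otherwise some state vanishes on $\Delta_1$, and its GNS representation yields a tempered $\sigma$ with $\ker\sigma(\Delta_1)\neq0$.
\end{proof}

\begin{rem}\label{products}
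Let $\Gamma=\Gamma_1\times\Gamma_2$ be finitely generated and assume that both restrictions $\pi\vert_{\Gamma_i}$ are non-amenable. Then $\Gamma$ has $(\FH_\pi)$. Indeed, if $\sigma\in\cJ(\pi)$, neither restriction of $\sigma$ has almost invariant vectors \cite{Be90}. A cocycle $b$ satisfies $(\sigma(g_1)-1)b(g_2)=(\sigma(g_2)-1)b(g_1)$ for $g_i\in\Gamma_i$, so it is bounded on each factor.
\end{rem}

\subsection{Gaussian actions}
Let $\pi:\Gamma\to\mathcal O(H)$. The Gaussian space $(X,\mu)$ is generated by centered Gaussian variables $W_\xi$, $\xi\in H$, with covariance $\langle\xi,\xi'\rangle$. The action is given by $W_\xi(g^{-1}x)=W_{\pi(g)\xi}(x)$. It is essentially free if $\pi$ is faithful, and weakly mixing if $\pi$ is. Its Koopman representation on $L^2_0(X)$ is $\bigoplus_{k\geq1}\Sym^k\pi$, which belongs to $\cJ(\pi)$. See \cite{Fu07,PS12}.

The space $\tilde X=X\times X$ is the Gaussian space of $\pi\oplus\pi$. For $\theta\in\R$ we have equivariant measure preserving maps
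\[x_\theta:\tilde X\to X,\qquad x_\theta(y,z)=\cos\theta\,y+\sin\theta\,z.\]
The rotations $R_\alpha$ of $\tilde X$ and the symmetry $\beta(y,z)=(y,-z)$ preserve the measure and commute with $\Gamma$. They satisfy $x_\theta\circ R_\alpha=x_{\theta+\alpha}$ and $x_\theta\circ\beta=x_{-\theta}$. If $F$ is a measurable map from $X$ to a separable metric space, then $F\circ x_\theta\to F\circ x_0$ in measure as $\theta\to0$.

\begin{thm}[Popa, {\cite[Theorem 3.1]{Po07}}; {\cite[Theorem 3.4]{Fu07}}]\label{untwist}
Let $\Gamma\curvearrowright X$ be weakly mixing and let $w$ be a cocycle into a Polish group with a bi-invariant metric. If the cocycles $w(g,y)$ and $w(g,z)$ of the diagonal action on $X\times X$ are cohomologous, then $w$ is cohomologous to a homomorphism.
\end{thm}

We will also use the following standard fact. If $\Gamma\curvearrowright X$ is weakly mixing and $\Gamma$ acts isometrically on a separable metric space, then every equivariant measurable map $\psi$ from $X$ to that space is essentially constant. Indeed $d(\psi(y),\psi(z))$ is constant by ergodicity, and the constant is $0$ by separability.

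\subsection{The target groups}
We allow Lie groups to have countably many components, so countable groups are Lie groups.

\begin{lem}\label{reduction}
A weakly mixing action which is $G$-cocycle superrigid for all Lie groups $G\in\Glc$ is $G$-cocycle superrigid for all $G\in\Glc$.
\end{lem}
\begin{proof}
By \cite{GM71}, a group $G\in\Glc$ has compact normal subgroups $K_i$, $i\in\N$, which decrease to $\{e\}$ and have Lie quotients. So $G$ is a closed subgroup of $L=\prod_iG/K_i$, which has a bi-invariant metric. By assumption, a $G$-valued cocycle can be written $w(g,x)=\varphi(gx)\delta(g)\varphi(x)^{-1}$ with $\varphi$ and $\delta$ valued in $L$. The map $\psi(x)=G\varphi(x)\in G\backslash L$ satisfies $\psi(gx)=\psi(x)\delta(g)^{-1}$, so it is constant. Thus $\varphi=\varphi_0\ell$, with $\varphi_0$ valued in $G$ and $\ell\in L$. Then $\varphi_0$ untwists $w$ inside $G$.
\end{proof}

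\begin{lem}\label{embedding}
Let $G\in\Glc$ be a Lie group. One can realize $G$ homeomorphically as a closed bounded subset of a separable real Hilbert space $(V,\vert\cdot\vert)$ so that the following holds.
\begin{enumerate}[(1)]
\item Left and right multiplication extend to commuting, strongly continuous, orthogonal actions of $G$ on $V$. Inversion extends to an orthogonal involution $v\mapsto v^*$ such that $(gvk)^*=k^{-1}v^*g^{-1}$.
\item There is a finite dimensional subspace $T\subset V$, invariant under $v\mapsto gvg^{-1}$, on which $v^*=-v$.
\item For each $\gamma>0$ there are a neighborhood $U$ of $e$ in $G$ and $r>0$ such that, for $g,k\in U$ and $v\in T$ with $\vert v\vert\leq r$,
\[\dist(g-k,T)\leq\gamma\vert g-k\vert\qquad\text{and}\qquad\dist(g+v,G)\leq\gamma\vert v\vert.\]
\end{enumerate}
\end{lem}
\begin{proof}
The identity has a basis of conjugation invariant neighborhoods. So $G$ is unimodular, and $\operatorname{Ad}(G)$ is bounded, hence preserves a Euclidean norm on the Lie algebra. In exponential coordinates, choose a smooth radial function $\psi\geq0$ with small support, attaining its maximum only at $e$. Extend it by zero. Then $\psi$ is invariant under conjugation and inversion.

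Take $V=L^2(G,\R)$ with $(gvk)(l)=v(g^{-1}lk^{-1})$ and $v^*(l)=v(l^{-1})$. Put $\iota(g)=g\psi=\psi g$. Then $g\iota(l)k=\iota(glk)$ and $\iota(g)^*=\iota(g^{-1})$. The map $\iota$ is smooth. Because of the strict maximum, it is an injective immersion. The function $\langle\iota(g),\iota(e)\rangle$ is continuous with compact support, so $\vert\iota(g)-\iota(e)\vert$ is bounded below outside each neighborhood of $e$. Hence $\iota$ is a homeomorphism onto a complete, thus closed, subset. This gives (1).

Let $T$ be the image of $d\iota_e$. Differentiating conjugation and inversion at $e$ gives (2). Near $\iota(e)$, the set $\iota(G)-\iota(e)$ is the graph of a smooth map from a neighborhood of $0$ in $T$ to $T^\perp$, whose differential at $0$ vanishes. This gives (3).
\end{proof}

For a countable group this is just $V=\ell^2(G)$ and $T=0$.

\subsection{The F\"ollmer drift}
Put $\cK=L^2([0,1])\otimes H$, and let $(\Omega,P)$ be the Gaussian space of the representation $1\otimes\pi$ on $\cK$. The variables $B_t(\xi)=W_{1_{[0,t]}\otimes\xi}$ form a cylindrical Brownian motion in $H$. Its filtration $(\mathcal F_t)$ is $\Gamma$-invariant, and $B_1$ defines a factor map $\Omega\to X$. We use this map to view functions on $X$ as functions on $\Omega$. For $u:\Omega\to\cK$ we write $(g\cdot u)(\omega)=(1\otimes\pi(g))u(g^{-1}\omega)$.

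\begin{lem}\label{drift}
To each probability density $f$ on $X$ which is bounded and bounded away from $0$, one can attach $u^f\in L^2(\Omega;\cK)$ so that:
\begin{enumerate}[(1)]
\item $u^{f\circ g^{-1}}=g\cdot u^f$ for all $g\in\Gamma$;
\item $\int\vert u^f-u^{f'}\vert^2f\,dP=2\int f\log(f/f')\,d\mu$;
\item for all $L>0$, the set $\{\vert u^f\vert^2\leq L,\ f>e^{2L}\}$ has measure at most $1/L$ for $fP$.
\end{enumerate}
\end{lem}
\begin{proof}
We use martingale representation, It\^o's formula and Girsanov's theorem for cylindrical Brownian motion; see \cite{DZ92}. The martingale $M_t=E(f\mid\mathcal F_t)$ is bounded and bounded away from $0$. So there is a unique predictable $u=u^f\in L^2(\Omega;\cK)$ with $dM_t=M_t\langle u_t,dB_t\rangle$. Uniqueness gives (1). By It\^o's formula,
\[\log f=\int_0^1\langle u_t,dB_t\rangle-\tfrac12\vert u\vert^2.\]
Put $Q=fP$. For predictable $v\in L^2(\Omega;\cK)$, Girsanov's theorem shows that
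\[N^v_t=\int_0^t\langle v_\tau,dB_\tau\rangle-\int_0^t\langle v_\tau,u_\tau\rangle\,d\tau\]
is a local martingale for $Q$, with quadratic variation $\int_0^t\vert v_\tau\vert^2d\tau$. Since $f$ is bounded, it is an $L^2(Q)$-martingale. With $u'=u^{f'}$ we obtain
\[\log f=N^u_1+\tfrac12\vert u\vert^2\qquad\text{and}\qquad\log(f/f')=N_1^{u-u'}+\tfrac12\vert u-u'\vert^2.\]
Integrating the second identity against $Q$ gives (2).

For (3), stop $N^u$ when its quadratic variation exceeds $L$. The final value of the stopped martingale has second moment at most $L$. On the set in (3) it equals $N_1^u$, which is larger than $3L/2$. Chebyshev's inequality concludes.
\end{proof}

\section{The key step}

Fix a free ultrafilter $\cU$ on $\N$. Let $\Gamma\curvearrowright X$ be a pmp action. Let $c_n:\Gamma\times X\to\mathcal O(V_n)$ be measurable cocycles, where the $V_n$ are separable real Hilbert spaces. They define orthogonal representations $\kappa_n$ on $L^2(X;V_n)$ by
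\[(\kappa_n(g)\xi)(gx)=c_n(g,x)\xi(x).\]
Denote by $(\kappa,\cH)$ their ultraproduct along $\cU$. It has two natural invariant subspaces:
\begin{itemize}
\item $\cH_b$, the closure of the classes of sequences $(\xi_n)$ with $\sup_n\Vert\xi_n\Vert_\infty<\infty$;
\item $\cH_c$, the space of classes of sequences $(\xi_n)$ with $\lim_\cU\Vert\xi_n\Vert_1=0$.
\end{itemize}

\begin{lem}\label{splitting}
We have $\cH_c=\cH_b^\perp$. The projection of $\xi=(\xi_n)$ onto $\cH_b$ is the weak limit, as $K\to\infty$, of the truncations $\xi^K=(\xi_n1_{\{\vert\xi_n\vert\leq K\}})$.
\end{lem}
\begin{proof}
Clearly $\cH_c\perp\cH_b$. If $\xi\perp\cH_b$, pairing with the bounded sequence $\xi_n/\vert\xi_n\vert$ (set to $0$ where $\xi_n=0$) shows that $\xi\in\cH_c$. Finally $\Vert\xi_n1_{\{\vert\xi_n\vert>K\}}\Vert_1\leq\Vert\xi_n\Vert_2^2/K$. So $\langle\xi-\xi^K,\eta\rangle\to0$ for every uniformly bounded sequence $\eta$, and $\xi^K\in\cH_b$.
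\end{proof}

The next theorem holds whatever the cocycles $c_n$ are.

\begin{thm}\label{keythm}
Let $\Gamma$ be finitely generated, and let $\Gamma\curvearrowright X$ be the Gaussian action of an orthogonal representation $\pi$. Then the restriction of $\kappa$ to $\cH_c$ belongs to $\cJ(\pi)$.
\end{thm}
\begin{proof}
It is enough to treat the cyclic subrepresentation generated by a unit vector $\xi=(\xi_n)\in\cH_c$. We truncate each $\xi_n$ at a large height, normalize it, and pass to a subsequence. So we may assume that each $\xi_n$ is bounded and that, as $n\to\infty$,
\[\Vert\xi_n\Vert_2=1,\qquad\Vert\xi_n\Vert_1\to0,\qquad\langle\kappa_n(g)\xi_n,\xi_n\rangle\to\langle\kappa(g)\xi,\xi\rangle\quad(g\in\Gamma).\]

\emph{Step 1: A quasi-invariant majorant.} Let $S$ be a finite symmetric generating set, with word length $\vert\cdot\vert$. Fix $A>\vert S\vert^2$ and put $p_k=Z^{-1}A^{-\vert k\vert}$ for $k\in\Gamma$, where $Z$ is chosen so that $\sum_kp_k=1$. Note that $\sum_k\sqrt{p_k}<\infty$. For $n\geq2$ define
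\[f_n(x)=\frac1n+\Big(1-\frac1n\Big)\sum_{k\in\Gamma}p_k\,\vert\xi_n(k^{-1}x)\vert^2.\]
This is a probability density which is bounded and bounded away from $0$. It satisfies
\begin{equation}\label{majorant}
\vert\xi_n\vert^2\leq2Zf_n,\qquad f_n\leq A^{\vert g\vert}f_n\circ g^{-1},\qquad\int\sqrt{f_n}\,d\mu\leq\frac1{\sqrt n}+\Vert\xi_n\Vert_1\sum_k\sqrt{p_k}\to0.
\end{equation}

\emph{Step 2: The direction of the drift is almost equivariant.} Put $u_n=u^{f_n}$ and $Q_n=f_nP$. By \eqref{majorant} and Lemma \ref{drift}(1),(2),
\begin{equation}\label{close}
\int\vert g\cdot u_n-u_n\vert^2\,dQ_n\leq2\vert g\vert\log A.
\end{equation}
For $L>0$ we have $Q_n(f_n\leq e^{2L})\leq e^L\int\sqrt{f_n}\,d\mu\to0$. So Lemma \ref{drift}(3) gives
\begin{equation}\label{large}
\limsup_nQ_n(\vert u_n\vert^2\leq L)\leq1/L.
\end{equation}
Let $\zeta_n=u_n/\vert u_n\vert$, and let $\zeta_n$ be a fixed unit vector where $u_n=0$. Where $u_n\neq0$ we have
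\[\vert g\cdot\zeta_n-\zeta_n\vert\leq2\,\vert g\cdot u_n-u_n\vert/\vert u_n\vert.\]
Hence \eqref{close} and \eqref{large} imply
\[\limsup_n\int\vert g\cdot\zeta_n-\zeta_n\vert^2\,dQ_n\leq\frac{4+8\vert g\vert\log A}{L}.\]
Since $L$ is arbitrary, the first inequality in \eqref{majorant} yields
\begin{equation}\label{equivariant}
\int\vert\xi_n\vert^2\,\vert g\cdot\zeta_n-\zeta_n\vert^2\,dP\to0\qquad\text{for all }g\in\Gamma.
\end{equation}

\emph{Step 3: Comparison of coefficients.} Let $\tilde\kappa_n$ be the representation on $L^2(\Omega;V_n)$ defined by the lift of $c_n$ to $\Omega$. The function $\Xi_n(\omega)=\xi_n(\omega)\otimes\zeta_n(\omega)$ is a unit vector in
\[L^2(\Omega;V_n\otimes\cK)=L^2(\Omega;V_n)\otimes L^2([0,1])\otimes H.\]
The group acts on this space by $\tilde\kappa_n\otimes1\otimes\pi\in\cJ(\pi)$. The coefficient of $\Xi_n$ at $g$ is
\[\int\langle(\kappa_n(g)\xi_n)(\omega),\xi_n(\omega)\rangle\,\langle(g\cdot\zeta_n)(\omega),\zeta_n(\omega)\rangle\,dP(\omega).\]
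It differs from $\langle\kappa_n(g)\xi_n,\xi_n\rangle$ by at most $\int\vert\kappa_n(g)\xi_n\vert\,\vert\xi_n\vert\,\vert g\cdot\zeta_n-\zeta_n\vert\,dP$. This tends to $0$ by the Cauchy--Schwarz inequality and \eqref{equivariant}. So $g\mapsto\langle\kappa(g)\xi,\xi\rangle$ is a pointwise limit of positive definite functions associated with members of $\cJ(\pi)$, as required.
\end{proof}

\section{Proof of the superrigidity theorems}

Let $\Gamma$ and $\pi$ be as in Theorem B, and let $S$ be a finite symmetric generating set. By Lemma \ref{reduction} it suffices to consider a cocycle $w:\Gamma\times X\to G$ into a Lie group $G\in\Glc$. We view $G$ inside $V$ as in Lemma \ref{embedding}.

The Koopman representation on $L^2_0(\tilde X)$ lies in $\cJ(\pi)$ and has no non-zero invariant vector. So $(\FH_\pi)$ implies that
\begin{equation}\label{gap}
L^2_0(\tilde X)\text{ has no almost invariant vectors.}
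\end{equation}

For $\theta\in\R$ define a representation $\kappa_\theta$ and an orthogonal involution $J$ on $L^2(\tilde X;V)$ by
\begin{align*}
(\kappa_\theta(g)\xi)(g\tilde x)&=w(g,x_\theta(\tilde x))\,\xi(\tilde x)\,w(g,x_{-\theta}(\tilde x))^{-1},\\
(J\xi)(\tilde x)&=\xi(\beta\tilde x)^*.
\end{align*}
They commute, by Lemma \ref{embedding}(1) and the identity $x_\theta\circ\beta=x_{-\theta}$. Let $\cA$ be the set of measurable maps $a:\tilde X\to G$ with $Ja=a$. It is closed in $L^2(\tilde X;V)$ and contains the constant map $e$. Put
\[E_\theta(a)=\max_{s\in S}\Vert\kappa_\theta(s)a-a\Vert_2.\]
The equality $E_\theta(a)=0$ means that $a$ is a cohomology between the cocycles $w\circ x_{-\theta}$ and $w\circ x_\theta$. Note that $E_\theta(e)\to0$ as $\theta\to0$.

\begin{prop}\label{contraction}
There is an integer $m\geq1$ with the following property. Suppose that $\vert\theta\vert\leq1/m$ and that $a\in\cA$ satisfies $\Vert a-e\Vert_2\leq1/m$ and $E_\theta(a)\leq1/m$. Then there is $a'\in\cA$ such that
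\[E_\theta(a')\leq\tfrac12E_\theta(a)\qquad\text{and}\qquad\Vert a'-a\Vert_2\leq mE_\theta(a).\]
\end{prop}
\begin{proof}
Suppose not, and let $(\theta_n,a_n)$ be a counterexample for $m=n$. Put $\varepsilon_n=E_{\theta_n}(a_n)$. Then $\varepsilon_n>0$, since otherwise $a'=a_n$ would work. Moreover $\theta_n\to0$, $\varepsilon_n\to0$ and $a_n\to e$ in $L^2$. All limits in $n$ below are taken along $\cU$.

Let $(\kappa,\cH)$ be the ultraproduct of the representations $\kappa_{\theta_n}$. The involution $J$ acts on $\cH$, commutes with $\kappa$, and preserves $\cH_b$ and $\cH_c$. A superscript $J$ denotes the space of $J$-fixed vectors. Put
\[b_n(g)=\varepsilon_n^{-1}\big(\kappa_{\theta_n}(g)a_n-a_n\big).\]
Since $\Vert b_n(g)\Vert_2\leq\vert g\vert$, this defines a cocycle $b:\Gamma\to\cH^J$.

\emph{Step 1: The bounded part of $b$ is tangent to $G$.} Let $\cT\subset\cH_b$ be the closure of the classes of uniformly bounded sequences of $T$-valued functions. Fix $g\in\Gamma$. The $G$-valued maps $a_n$ and $\kappa_{\theta_n}(g)a_n$ both tend to $e$ in measure. By the first inequality in Lemma \ref{embedding}(3), for each $K$ the $T^\perp$-component of $b_n(g)1_{\{\vert b_n(g)\vert\leq K\}}$ tends to $0$ in measure. Being bounded, it tends to $0$ in $L^2$. So $b(g)^K\in\cT$. By Lemma \ref{splitting}, the projection of $b(g)$ onto $\cH_b$ lies in $\cT$. Thus
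\[b(g)\in\cT^J\oplus\cH_c^J\qquad\text{for all }g\in\Gamma.\]

\emph{Step 2: This subspace is invariant and belongs to $\cJ(\pi)$.} For $\cH_c^J$ this is Theorem \ref{keythm}, applied to $\tilde X$ and $\pi\oplus\pi$.

As for $\cT$, recall that $w(g,x_{\pm\theta_n})\to w(g,x_0)$ in measure. Since $T$ is finite dimensional, $lvl'\to v$ uniformly on the unit ball of $T$ as $l,l'\to e$ in $G$. It follows that $\Vert\kappa_{\theta_n}(g)\xi_n-\kappa_0(g)\xi_n\Vert_2\to0$ for every uniformly bounded $T$-valued sequence $(\xi_n)$. The representation $\kappa_0$ preserves $L^2(\tilde X;T)$. So $\cT$ is invariant, and $\kappa$ acts on it as the ultrapower of $\kappa_0$.

Now $\kappa_0$ is twisted by a cocycle which depends only on the first coordinate $y$. So on $L^2(\tilde X;T)=L^2(X;T)\otimes L^2(X)$ it is the tensor product of some representation with the Koopman representation of the second coordinate $z$. For $T$-valued $\xi$ we have $J\xi=-\xi\circ\beta$. Hence the $J$-fixed vectors are odd in $z$, and they lie in $L^2(X;T)\otimes L_0^2(X)$. This representation belongs to $\cJ(\pi)$, and so does $\cT^J$.

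\emph{Step 3: A linear correction.} By $(\FH_\pi)$ there are $\eta'\in\cT^J$ and $\eta''\in\cH_c^J$ such that $b(g)=\kappa(g)\eta-\eta$ for all $g$, where $\eta=\eta'+\eta''$. Choose $J$-fixed, $L^2$-bounded representatives $(\eta_n')$ and $(\eta_n'')$, with $\eta_n'$ valued in $T$. Put $\eta_n=\eta_n'+\eta_n''$ and $\xi_n=a_n-\varepsilon_n\eta_n$. Then $J\xi_n=\xi_n$ and
\begin{equation}\label{improved}
\Vert\kappa_{\theta_n}(s)\xi_n-\xi_n\Vert_2=o(\varepsilon_n)\qquad(s\in S).
\end{equation}

\emph{Step 4: Returning to $G$.} Consider the scalar functions
\[\phi_n(\tilde x)=\varepsilon_n^{-1}\dist(\xi_n(\tilde x),G)\leq\vert\eta_n(\tilde x)\vert.\]
They are bounded in $L^2$, and
\[\phi_n\leq\varepsilon_n^{-1}\dist(a_n-\varepsilon_n\eta_n',G)+\vert\eta_n''\vert.\]
The last term tends to $0$ in $L^1$. The first term tends to $0$ in measure by the second inequality in Lemma \ref{embedding}(3), because $a_n\to e$ in measure and $(\eta_n')$ is bounded in $L^2$. So $\phi_n\to0$ in measure, and therefore $\int\phi_n\to0$.

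The function $\dist(\cdot,G)$ is $1$-Lipschitz and invariant under left and right multiplication by $G$. Hence \eqref{improved} gives $\Vert\phi_n\circ s^{-1}-\phi_n\Vert_2\to0$ for $s\in S$. By \eqref{gap} we conclude that $\Vert\phi_n\Vert_2\to0$.

Since $G$ is closed and separable, we can choose a measurable map $a_n':\tilde X\to G$ with $\vert a_n'-\xi_n\vert\leq2\dist(\xi_n,G)$. We make this choice on a fundamental domain of $\beta$ and extend it by $a_n'(\beta\tilde x)=a_n'(\tilde x)^{-1}$. The inequality persists because $J\xi_n=\xi_n$. Thus $a_n'\in\cA$ and $\Vert a_n'-\xi_n\Vert_2=o(\varepsilon_n)$. Together with \eqref{improved}, this gives
\[E_{\theta_n}(a_n')=o(\varepsilon_n)\qquad\text{and}\qquad\Vert a_n'-a_n\Vert_2=O(\varepsilon_n).\]
For $\cU$-almost every $n$, this contradicts the choice of $(\theta_n,a_n)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $m$ as in Proposition \ref{contraction}. Choose $\theta>0$ such that $2N\theta$ is a right angle for some integer $N$, and so small that $\theta\leq1/m$ and $E_\theta(e)\leq1/(2m^2)$. Starting from $a_0=e$, the proposition gives inductively $a_j\in\cA$ with
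\[E_\theta(a_j)\leq2^{-j}E_\theta(e)\qquad\text{and}\qquad\Vert a_{j+1}-a_j\Vert_2\leq2^{-j}mE_\theta(e).\]
Its hypotheses hold at each stage, since $\Vert a_j-e\Vert_2\leq2mE_\theta(e)\leq1/m$. The limit $a\in\cA$ satisfies $E_\theta(a)=0$. So $w\circ x_{-\theta}$ and $w\circ x_\theta$ are cohomologous.

Composing with rotations, we see that $w\circ x_\alpha$ and $w\circ x_{\alpha+2\theta}$ are cohomologous for every $\alpha$. After $N$ steps, $w(g,y)$ and $w(g,z)$ are cohomologous. Theorem \ref{untwist} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C]
Since $\pi$ is non-amenable, no $\pi\otimes\rho$ has almost invariant vectors \cite{Be90}. Hence every $\sigma\in\cJ(\pi)$ is weakly mixing. Moreover $\cJ(\sigma)\subset\cJ(\pi)$. So (1) implies (2) by Theorem B, and (2) trivially implies (3).

Suppose that $H^1(\Gamma,\sigma)\neq0$ for some unitary $\sigma\in\cJ(\pi)$. Restricting to the closed span of the range of an unbounded cocycle, we may take $\sigma$ separable. The underlying orthogonal representation has complexification $\sigma\oplus\bar\sigma\in\cJ(\pi)$. By the theorem of Peterson and Sinclair recalled in the introduction, its Gaussian action is not $\T$-cocycle superrigid. So (3) implies (1). The last assertion is Proposition \ref{laplacian}.
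\end{proof}

We now pass to von Neumann algebras. Popa and Vaes proved that for any free ergodic pmp action of a non-elementary hyperbolic group, $L^\infty(X)$ is the unique Cartan subalgebra of the crossed product up to unitary conjugacy \cite[Theorem 1.1]{PV14}. The deduction below is standard \cite{Po07}.

\begin{thm}\label{wstar}
Let $\Gamma$ be an ICC non-elementary hyperbolic group. Let $\pi$ be a faithful weakly mixing orthogonal representation such that $\Gamma$ has $(\FH_\pi)$, and let $\Gamma\curvearrowright X$ be its Gaussian action. Then for every free ergodic pmp action $\Lambda\curvearrowright Y$, every isomorphism $\Theta:L^\infty(X)\rtimes\Gamma\to L^\infty(Y)\rtimes\Lambda$ has the form \eqref{standard} up to unitary conjugacy.
\end{thm}
\begin{proof}
We may assume that $\Theta(L^\infty(X))=L^\infty(Y)$. On this subalgebra, $\Theta$ is implemented by an orbit equivalence $\Phi:X\to Y$ \cite{FM77}. Write $\Phi(gx)=w(g,x)\Phi(x)$. By Theorem B, $w(g,x)=\varphi(gx)\delta(g)\varphi(x)^{-1}$. So $\Psi(x)=\varphi(x)^{-1}\Phi(x)$ satisfies $\Psi(gx)=\delta(g)\Psi(x)$.

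If $g\in\ker\delta$ and $\varphi(gx)=\varphi(x)$, then $\Phi(gx)=\Phi(x)$, so $g=e$. Hence the translates under $\ker\delta$ of a level set of $\varphi$ are pairwise disjoint. So $\ker\delta$ is finite, and it is trivial because $\Gamma$ is ICC.

If $\Psi(x)=\Psi(x')$, then $x'=gx$ for some $g$, and $\delta(g)$ fixes $\Psi(x)$. So $\Psi$ is injective. It preserves the measure on each level set of $\varphi$. It is therefore an isomorphism of probability spaces, and $\Psi\Phi^{-1}$ lies in the full group of $\Lambda\curvearrowright Y$. In particular $\Psi$ is an orbit equivalence, which forces $\delta$ to be onto.

After a unitary conjugacy we may assume that $\Phi=\Psi$. The unitaries $\Theta(u_g)v_{\delta(g)}^*$ then commute with $L^\infty(Y)$. So they belong to $L^\infty(Y)$ and form a $\T$-valued cocycle. By Theorem B, conjugating by a unitary of $L^\infty(Y)$ turns this cocycle into a character.
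\end{proof}

\section{An application to hyperbolic lattices}

Let $\Gamma<\bG$ be as in Theorem A. The group $\Gamma$ is hyperbolic and ICC. Let $K$ be the stabilizer of $o$. In this section we write $\vert g\vert=d(o,go)$ and $B_r=\{g\in\bG:\vert g\vert\leq r\}$.

We use three standard facts about $\bH$; see \cite{He84}. The group $K$ is transitive on the spheres centered at $o$, and bi-$K$-invariant measures commute under convolution. The sphere of radius $r$ has area asymptotic to a constant times $e^{\hh r}$. Finally, let $\mathbf b$ be a Busemann function with $\mathbf b(o)=0$. The mean of $e^{-s\mathbf b}$ over the sphere of radius $r$ is a spherical function, and it is $O(e^{(s-\hh)r})$ when $s>\hh/2$.

\begin{lem}\label{normbound}
Let $\sigma$ be a unitary representation of $\Gamma$, and put $\Sigma=\Ind_\Gamma^\bG\sigma$. For $s>\max(\hh(\sigma),\hh/2)$ there is $C$ such that $\Vert\Sigma(F)\Vert\leq Ce^{sr}$ whenever $r\geq1$ and $\vert F\vert\leq1_{B_r}$.
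\end{lem}
\begin{proof}
Induction preserves weak containment, so we may assume that $\sigma$ itself satisfies \eqref{poincare}. Put $W(g)=e^{-s\vert g\vert}$. For $\varphi\in C_c(\bG)$ and $\xi\in D$, consider the vector $x\mapsto\sum_{\gamma\in\Gamma}\varphi(x\gamma)\sigma(\gamma)\xi$ of $\Sigma$. These vectors span a dense subspace $D'$. The coefficient at $g$ of two of them is
\[\sum_{\gamma\in\Gamma}\langle\sigma(\gamma)\xi,\xi'\rangle\int_\bG\varphi(g^{-1}x\gamma)\overline{\varphi'(x)}\,dx.\]
By \eqref{poincare}, it follows that $\int\vert\langle\Sigma(g)\eta,\eta\rangle\vert W(g)\,dg<\infty$ for all $\eta\in D'$.

Given $g\in\bG$, let $\mathbf b$ be the Busemann function of a geodesic ray from $o$ through $go$. The triangle inequality gives $d(y,go)\geq\vert g\vert+\mathbf b(y)$ for all $y\in\bH$. Hence, for some $C\geq1$ independent of $r$ and $g$,
\[(1_{B_r}*W)(g)\leq W(g)\int_{B_r}e^{-s\mathbf b(ko)}\,dk\leq Ce^{sr}W(g).\]
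Since $1_{B_r}\leq e^{sr}W$, we get $\vert(F^**F)^{*j}\vert\leq(Ce^{sr})^{2j}W$ for all $j\geq1$. So for $\eta\in D'$,
\[\langle(\Sigma(F)^*\Sigma(F))^j\eta,\eta\rangle=O\big((Ce^{sr})^{2j}\big)\qquad(j\to\infty).\]
As in \cite{CHH88}, this shows that the spectral measure of $\eta$ is supported in $[0,C^2e^{2sr}]$. The result follows by density.
\end{proof}

\begin{prop}\label{vanishing}
If $\hh(\pi)<\hh-1$, then $\pi$ is weakly mixing and $\Gamma$ has $(\FH_\pi)$.
\end{prop}
\begin{proof}
Condition \eqref{poincare} passes from $\sigma_0$ to $\sigma_0\otimes\rho$. So $\hh(\sigma)\leq\hh(\pi)$ for every $\sigma\in\cJ(\pi)$. Fix such a $\sigma$ and put $\Sigma=\Ind_\Gamma^\bG\sigma$. Since $\hh>2$, we can choose $s$ with $\max(\hh(\pi),\hh/2)<s<\hh-1$.

For large $r$, take a smooth bi-$K$-invariant probability density $\nu\leq2\cdot1_{B_r}/\vol(B_r)$. By Lemma \ref{normbound}, $\Vert\Sigma(\nu)\Vert<1$. In particular $\sigma$ has no non-zero invariant vector. Taking $\sigma=\pi\otimes\pi$, we see that $\pi$ is weakly mixing.

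By Shapiro's lemma for cocompact lattices \cite{Bl79}, $H^1(\Gamma,\sigma)\simeq H^1(\bG,\Sigma)$. So we must show that a continuous affine isometric action of $\bG$ with linear part $\Sigma$ has a fixed point.

Averaging with respect to $\nu$ is a strict contraction, so it has a unique fixed point $v$. Averaging with respect to any compactly supported bi-$K$-invariant probability measure commutes with it, and hence fixes $v$ as well. Therefore $f(go)=g\cdot v$ is a well defined smooth equivariant map on $\bH$ with the mean value property. So $f$ is harmonic.

By equivariance, $\Vert f(x)-f(y)\Vert^2=F(d(x,y))$ for some function $F$. The Laplacian of $x\mapsto F(d(o,x))$ is the constant $c=2\Vert df\Vert_{\mathrm{HS}}^2$. By the divergence theorem, $F'(r)$ equals $c$ times the ratio of the volume of a ball of radius $r$ to the area of its boundary. Thus $F'(r)\to c/\hh$. If $c=0$, then $v$ is fixed by $\bG$. Assume for a contradiction that $c>0$.

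Choose a totally geodesic plane of curvature $-1$ through $o$. Let $(a_r)$ be the transvections along a geodesic through $o$ in this plane. Let $y_t$ be the unit speed geodesic of the plane which is perpendicular to it at $y_0=o$. Then
\[\cosh d(y_t,a_ry_{t'})=\cosh t\,\cosh t'\,\cosh r-\sinh t\,\sinh t'.\]
At $t=t'=0$, the first derivatives of this distance in $t$ and $t'$ vanish, and its mixed derivative is $-1/\sinh r$. Put $\xi=df_o(\dot y_0)$. Applying $\partial_t\partial_{t'}$ to $\Vert f(y_t)-f(a_ry_{t'})\Vert^2$, we obtain
\[\operatorname{Re}\langle\Sigma(a_r)\xi,\xi\rangle=\frac{F'(r)}{2\sinh r}\geq c_1e^{-r}\]
for large $r$, with $c_1>0$.

The vector $\xi$ is $K$-finite. So the functions $(k,k')\mapsto\langle\Sigma(ka_rk')\xi,\xi\rangle$ lie in a finite dimensional subspace of $C(K\times K)$ which does not depend on $r$. On this subspace the $L^1$-norm dominates a multiple of the uniform norm. Integrating in polar coordinates, we get
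\[\int_{B_r}\vert\langle\Sigma(g)\xi,\xi\rangle\vert\,dg\geq c_2e^{(\hh-1)r}\]
for large $r$, with $c_2>0$. By Lemma \ref{normbound}, the left hand side is at most $Ce^{sr}\Vert\xi\Vert^2$. This contradicts $s<\hh-1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The positive assertions follow from Proposition \ref{vanishing}, Theorem B and Theorem \ref{wstar}.

For the last assertion we use \cite{Sh00}: the group $\bG$ has an irreducible unitary representation with non-zero first cohomology whose $K$-finite coefficients are $O(e^{-t\vert g\vert})$ for every $t<1$. Let $\pi$ be its restriction to $\Gamma$, viewed as an orthogonal representation. It is mixing, hence faithful since $\Gamma$ is ICC, and $\hh(\pi)\leq\hh-1$. An unbounded cocycle of $\bG$ remains unbounded on the cocompact subgroup $\Gamma$. So by \cite{PS12}, the Gaussian action has a $\T$-valued cocycle $(c_g)$ which is not cohomologous to a character. The positive assertions then force $\hh(\pi)=\hh-1$.

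Consider the automorphism $au_g\mapsto ac_gu_g$. Suppose that conjugating it by a unitary $u$ gives the form \eqref{standard}. Then $u$ normalizes $L^\infty(X)$, and $\Psi(x)=k(x)x$ for a measurable map $k:X\to\Gamma$. The equivariance of $\Psi$ reads $k(gx)=\delta(g)k(x)g^{-1}$, so $k$ is constant by weak mixing. Hence $u$ is the product of $u_k$ and a unitary of $L^\infty(X)$. Then $(c_g)$ is cohomologous to a character, a contradiction.
\end{proof}

\begin{rem}\label{exponents}
The critical exponent is easy to estimate.
\begin{itemize}
\item If $\pi$ is tempered, then $\hh(\pi)=0$: take $\sigma_0=\lambda$ in \eqref{poincare}. A non-zero tempered representation of $\Gamma$ is faithful, since $\Gamma$ has no non-trivial amenable normal subgroup.
\item If $\pi$ has a dense subspace with coefficients in $\ell^p$, then $\hh(\pi)\leq\hh(1-1/p)$ by H\"older's inequality. This is less than $\hh-1$ when $p<\hh$.
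\item If $\pi^{\otimes k}$ is tempered, then $\hh(\pi)\leq\hh(1-1/(2k))$. Indeed, by the rapid decay property \cite{dH88}, the $\ell^2$-norm on $\Gamma\cap B_r$ of a tempered coefficient grows polynomially in $r$. Apply this to the $k$-th power of a coefficient of $\pi$, and use H\"older's inequality.
\item For a subgroup $\Gamma_0<\Gamma$, the exponent $\hh(\ell^2(\Gamma/\Gamma_0))$ is at most the critical exponent of the Poincar\'e series of $\Gamma_0$. So Theorem A applies to many actions which are not mixing.
\end{itemize}
\end{rem}

\begin{rem}
The bound $\hh-1$ cannot be raised for countable targets either. Suppose that $\bH$ is real and that $\Gamma\backslash\bH$ contains a closed immersed totally geodesic hypersurface. Let $\mathcal W$ be the locally finite family of its lifts, and take $o$ outside all of them. The representation $\pi=\ell^2(\mathcal W)$ has $\hh(\pi)\leq n-2=\hh-1$, and its Gaussian space is $\R^{\mathcal W}$.

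Let $w(g,x)\in\{\pm1\}$ be the product of the signs of the coordinates $x_\Pi$, over the hyperplanes $\Pi\in\mathcal W$ which separate $o$ from $g^{-1}o$. This is a cocycle. If it were cohomologous to a homomorphism, the correlation of $w(g,x_0)$ and $w(g,x_\theta)$ would tend to $1$ as $\theta\to0$, uniformly in $g$. But for small $\theta>0$ this correlation is $\varrho^{N(g)}$, where $0<\varrho<1$ depends only on $\theta$ and $N(g)$ is the number of separating hyperplanes. The function $N$ is unbounded on the powers of any element whose axis crosses a hyperplane of $\mathcal W$ transversally.
\end{rem}

\begin{thebibliography}{BTD18}

\bibitem[BN20]{BN20} U. Bader, P. Nowak, \emph{Group algebra criteria for vanishing of cohomology}, J. Funct. Anal. 279 (2020).

\bibitem[Be90]{Be90} M. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. 100 (1990).

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

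\bibitem[Bl79]{Bl79} P. Blanc, \emph{Sur la cohomologie continue des groupes localement compacts}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[Bo13]{Bo13} R. Boutonnet, \emph{W$^*$-superrigidity of mixing Gaussian actions of rigid groups}, Adv. Math. 244 (2013).

\bibitem[BTD18]{BTD18} L. Bowen, R. Tucker-Drob, \emph{Superrigidity, measure equivalence, and weak Pinsker entropy}, arXiv:1805.03552.

\bibitem[CI10]{CI10} I. Chifan, A. Ioana, \emph{Ergodic subequivalence relations induced by a Bernoulli action}, Geom. Funct. Anal. 20 (2010).

\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[CMP25]{CMP25} E. Cs\'oka, P. Mester, G. Pete, \emph{Quantitative indistinguishability and sparse and dense clusters in factor of IID percolations}, arXiv:2512.07740.

\bibitem[DZ92]{DZ92} G. Da Prato, J. Zabczyk, \emph{Stochastic equations in infinite dimensions}, Cambridge University Press, 1992.

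\bibitem[Di22]{Di22} C. Ding, \emph{First $\ell^2$-Betti numbers and proper proximality}, arXiv:2211.05951.

\bibitem[FM77]{FM77} J. Feldman, C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras II}, Trans. Amer. Math. Soc. 234 (1977).

\bibitem[F\"o85]{Fo85} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985.

\bibitem[Fr25]{Fr25} M. Fr\k{a}czyk, \emph{Infinitesimal containment and sparse factors of iid}, arXiv:2512.09301.

\bibitem[Fu07]{Fu07} A. Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. (2007).

\bibitem[Gr91]{Gr91} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[GM71]{GM71} S. Grosser, M. Moskowitz, \emph{Compactness conditions in topological groups}, J. Reine Angew. Math. 246 (1971).

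\bibitem[dH88]{dH88} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem[He84]{He84} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Io11]{Io11} A. Ioana, \emph{W$^*$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Io18]{Io18} A. Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the ICM 2018, arXiv:1712.00151.

\bibitem[IPV13]{IPV13} A. Ioana, S. Popa, S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

\bibitem[Le13]{Le13} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).

\bibitem[L\"u02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

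\bibitem[PS12]{PS12} J. Peterson, T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[Po07]{Po07} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. 170 (2007).

\bibitem[Po08]{Po08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem[PV14]{PV14} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[Sh00]{Sh00} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. 152 (2000).

\bibitem[TD20]{TD20} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).

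\end{thebibliography}

\end{document}
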